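\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bb}{\mathbb}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\cG}{\mathcal G}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\pr}{\mathrm{pr}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Tor}{Tor}

\title{On the diagonal of cyclic cubic threefolds\\ over fields of transcendence degree one}
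\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that there is a smooth complex cubic threefold $x_4^3=F(x_0,\dots,x_3)$, defined over a field of transcendence degree one over $\bb Q$, which has no decomposition of the diagonal and is therefore neither stably nor retract rational. The obstruction is a trilinear form built from cup products of $\alpha_2$-torsors on curves. We evaluate it at a point of a unitary Shimura variety modulo $2$ where several complete supersingular curves meet. As a corollary, we obtain one-parameter families of cyclic cubic threefolds over $\overline{\bb Q}$, Zariski dense among all cyclic cubic threefolds, whose fibres over transcendental points are all stably irrational. The case of number fields remains open.
\end{abstract}

\tableofcontents

\section{Introduction}

This article is concerned with the fields over which stably irrational cubic threefolds can be defined. The torsion order $\Tor(X)$ of a smooth projective rationally connected complex variety $X$ is the least positive integer $e$ such that $e\Delta_X$ is rationally equivalent to the sum of $e(\{x\}\times X)$ and a cycle which does not dominate the second factor. One says that $X$ has a decomposition of the diagonal if $\Tor(X)=1$. This is the case whenever $X$ is stably or retract rational. The degeneration method of Voisin \cite{Voisin2015} and Colliot-Th\'el\`ene--Pirutka \cite{CTP} has by now shown that $\Tor(X)>1$ for very general hypersurfaces of degree at least four in every dimension \cite{Hotchkiss,BBPZ}. Since one may degenerate to positive characteristic, the method also produces examples over number fields \cite{CTP,Totaro}.

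Cubic threefolds behave differently. Let $X\subset\bb P^4_{\bb C}$ be a smooth cubic with intermediate Jacobian $(JX,\theta)$. By Clemens--Griffiths \cite{CG}, $X$ is irrational and has a unirational parametrisation of degree two, so that $\Tor(X)$ divides $2$. Voisin proved that $\Tor(X)=1$ if and only if the minimal class $\theta^4/4!$ is algebraic, and that this happens on a nonempty countable union of subvarieties of codimension at most three in the moduli space \cite[Thm.~1.7]{Voisin2017}. Tschinkel--Zhang have even found smooth cubic threefolds over $\bb Q$ which are stably rational \cite{TZ}.

In the other direction, Engel, de Gaay Fortman and Schreieder showed that $\Tor(X)=2$ for very general $X$ \cite{EFS}. They study the monodromy around all ten branches of the discriminant through the Segre cubic at once. Their theorem applies to cubics whose moduli generate a field of transcendence degree ten, and it leaves open how many transcendental parameters are really needed. We show that one is enough, and that the example can be chosen to be \emph{cyclic}, that is, a triple cover of $\bb P^3$ branched along a cubic surface.

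\begin{theorem}\label{thm:main}
There are a finitely generated field $K\subset\bb C$ of transcendence degree one over $\bb Q$ and a cubic form $F\in K[x_0,\dots,x_3]$ such that
\[
X=\{x_4^3=F(x_0,\dots,x_3)\}\subset\bb P^4_{\bb C}
\]
is smooth and no odd multiple of $\theta^4/4!\in H^8(JX,\bb Z)$ is algebraic. In particular, $X$ has no decomposition of the diagonal. The surface $\{F=0\}$ can be chosen outside any given proper closed subset, defined over $\bb Q$, of the moduli space of smooth cubic surfaces.
\end{theorem}

In terms of families, this reads as follows.

\begin{corollary}\label{cor:family}
There are an integral curve $B$ over $\overline{\bb Q}$ and a non-isotrivial family $\mathcal X\to B$ of smooth cyclic cubic threefolds such that
\[
\Tor(\mathcal X_b)=2\qquad\text{for every } b\in B(\bb C)\setminus B(\overline{\bb Q}).
\]
None of these fibres is stably or retract rational. The images of such curves $B$ are Zariski dense in the moduli space of smooth cubic surfaces.
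\end{corollary}

We do not obtain an example over a number field, and the curve $B$ is not explicit.

The proof takes place at the prime $2$. If an odd multiple of the minimal class of an abelian variety $A$ is algebraic, then an odd multiple of the identity of $A^\vee$ factors through Jacobians. Let $E$ be the supersingular elliptic curve in characteristic two. In Section~\ref{sec:obstruction} we attach to such a factorisation in characteristic two, and to homomorphisms $f,f'\colon A\to E$ and $h\colon E\to A$, a regular function $T(f,f',h)$ on the base. Its values for $f=f'$ are prescribed. Its other values depend on the factorisation, but they are constant along complete curves, and this forces some of them to vanish.

By Allcock--Carlson--Toledo \cite{ACT}, intermediate Jacobians of cyclic cubic threefolds fill an open subset of a unitary Shimura variety, see Section~\ref{sec:cyclic}. In Section~\ref{sec:fermat} we construct finitely many complete curves through one point of its reduction modulo $2$, and we show that the conditions which they impose on $T$ contradict each other. In Section~\ref{sec:lifting} we place all these curves in the special fibre of a single arithmetic surface. Its function field has transcendence degree one over $\bb Q$:
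\[
\text{curves through a point modulo }2\ \rightsquigarrow\ \text{arithmetic surface}\ \rightsquigarrow\ \text{curve of cubics over }\overline{\bb Q}.
\]
Theorem~\ref{thm:main} and Corollary~\ref{cor:family} are deduced in Section~\ref{sec:applications}.

\begin{remark}
Decompositions of the diagonal specialise \cite{Voisin2015}. Hence Theorem~\ref{thm:main} implies the corresponding statement for very general cyclic cubic threefolds, and it gives another proof of the stable irrationality theorem of \cite{EFS}. We use neither matroids nor computer calculations.
\end{remark}

\begin{remark}
The link between the minimal class and direct factors of Jacobians is studied in \cite{BdGF,Voisin2024}, and it is also the first step in \cite{EFS}. Cup products in the flat cohomology of curves go back to Artin--Milne \cite{AM}. Our invariant is close in spirit to Petrov's obstructions to formality in characteristic $p$ \cite{Petrov}. The complete curves are built by the method of Moret-Bailly \cite{MB}. They are the analogues at $2$ of the Fermat curves which Vollaard found in supersingular loci at odd inert primes \cite{Vollaard}.
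\end{remark}

The following table summarises the position of our result. The field in the first column is a field of definition; all properties refer to the base change to $\bb C$.

\begin{center}
\renewcommand{\arraystretch}{1.15}
\begin{tabular}{l|l|l}
field of definition & smooth cubic threefolds & reference\\ \hline
transcendence degree $10$ & $\Tor(X)=2$ for generic moduli & \cite{EFS}\\
transcendence degree $1$ & $\Tor(X)=2$ for suitable cyclic $X$ & Theorem~\ref{thm:main}\\
number field & stably rational examples exist & \cite{TZ}\\
number field & can $\Tor(X)$ be $2$? & open
\end{tabular}
\end{center}

\paragraph{Notation.}
Let $\omega\in\bb C$ be a primitive third root of unity and $\Lambda=\bb Z[\omega]$. Let $W\subset\overline{\bb Q}\subset\bb C$ be a strict henselisation of $\Lambda_{(2)}$. It is a discrete valuation ring with uniformiser $2$ and residue field $k=\overline{\bb F}_2$. We identify $\Lambda/2$ with $\bb F_4\subset k$, where conjugation becomes squaring. We write $\Fr$ for Frobenius. Cohomology with coefficients in a group scheme is fppf cohomology.

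Let $E$ be the supersingular elliptic curve $y^2+y=x^3$ over $k$. We let $\omega$ act by $(x,y)\mapsto(\omega x,y)$. Then $c\in\Lambda$ acts by $c$ on $\Lie E$ and by $c^2$ on $H^1(E,\cO)$. We write $\bar E$ for the same curve with the conjugate action.

\section{Obstruction to the algebraicity of the minimal class}\label{sec:obstruction}

\subsection{Presentations by curves}

\begin{definition}
Let $A\to S$ be an abelian scheme and $m\in\bb Z$. A \emph{presentation of $A$ of degree $m$} is a finite collection $P=(C_i,c_i,\nu_i)_i$, where
\begin{enumerate}
\item $C_i\to S$ is a stable one-pointed curve of positive genus,
\item $c_i\colon C_i\to A$ is an $S$-morphism which sends the marked section to zero,
\item $\nu_i\colon\Pic^0_{C_i/S}\to A^\vee$ is a homomorphism,
\end{enumerate}
such that $\sum_i\nu_i\circ c_i^*$ is multiplication by $m$ on $A^\vee$.
\end{definition}

\begin{lemma}\label{lem:minimal}
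Let $(A,\theta)$ be a principally polarised complex abelian variety of dimension $n$. If $m\,\theta^{n-1}/(n-1)!$ is algebraic, then $A$ has a presentation of degree $m$.
\end{lemma}

\begin{proof}
Write the class as $\sum_i m_i\,c_{i*}[C_i]$, with $m_i\in\bb Z$ and non-constant maps $c_i$ from smooth projective connected curves. These have positive genus. After a translation, $c_i$ sends a chosen point to zero.

A class $\beta\in H_2(A,\bb Z)$ defines the alternating form $(a,b)\mapsto\int_\beta a\cup b$ on $H^1(A,\bb Z)$, and hence a map $H_1(A^\vee,\bb Z)\to H_1(A,\bb Z)$ which depends linearly on $\beta$. For $\beta=c_{i*}[C_i]$ this map is induced, up to a universal sign, by
\[
A^\vee\xrightarrow{c_i^*}\Pic^0_{C_i}\cong\Alb(C_i)\xrightarrow{c_{i*}}A.
\]
For the minimal class it is induced by an isomorphism, namely the inverse of the polarisation up to sign. Thus $\sum_i m_i\,c_{i*}c_i^*=m\psi$ for an isomorphism $\psi\colon A^\vee\to A$, and we take $\nu_i=m_i\,\psi^{-1}\circ c_{i*}$.
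\end{proof}

\begin{lemma}\label{lem:extend}
\begin{enumerate}
\item[(a)] Let $A$ be an abelian variety over an algebraically closed field $L$. If $A$ has a presentation of degree $m$ over some field extension of $L$, then it has one over $L$.
\item[(b)] Let $S$ be an integral excellent noetherian scheme, $A\to S$ an abelian scheme and $P$ a presentation of the geometric generic fibre. Then there is a proper, surjective and generically finite morphism $S'\to S$, with $S'$ normal and integral, such that $P$ extends to a presentation of $A_{S'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), spread the presentation out over an $L$-variety and restrict it to an $L$-point.

For (b), note that $P$ is defined over a finite extension of the function field of $S$. The stack of stable one-pointed curves of given genus is proper over $\bb Z$ and has a finite cover by a scheme, see \cite[2.24]{deJong}. We may therefore choose $S'$ such that all $C_i$ extend to stable pointed curves over $S'$. The group schemes $\Pic^0_{C_i/S'}$ are semi-abelian. Over a normal noetherian base, a homomorphism between the generic fibres of two semi-abelian schemes extends uniquely \cite[Prop.~I.2.7]{FC}. Hence $\nu_i$ and $c_i^*$ extend, and the relation $\sum_i\nu_i c_i^*=m$ persists.

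It remains to extend $c_i$. Since $C_i$ has a section, the extension of $c_i^*$ is given by a line bundle on $C_i\times_{S'}A_{S'}^\vee$ which is trivial along the marked section. This bundle defines a morphism $C_i\to\Pic_{A_{S'}^\vee/S'}$ sending the marked section to zero. The fibres of $C_i$ are connected, so the morphism lands in $\Pic^0_{A_{S'}^\vee/S'}=A_{S'}$. It extends $c_i$.
\end{proof}

\subsection{Cup products of \texorpdfstring{$\alpha_2$}{alpha2}-torsors}

On every $k$-scheme $Y$ we have the exact sequence
\[
0\to\alpha_2\to\bb G_a\xrightarrow{\Fr}\bb G_a\to0,
\]
with boundary map $\delta\colon H^1(Y,\cO)\to H^2(Y,\alpha_2)$. The field $k$ acts on $\alpha_2$ by multiplication, and
\begin{equation}\label{eq:semilinear}
\delta(c^2v)=c\,\delta(v)\qquad(c\in k).
\end{equation}
The multiplication $\alpha_2\times\alpha_2\to\alpha_2$ induces a symmetric $k$-bilinear cup product from $H^1(Y,\alpha_2)$ to $H^2(Y,\alpha_2)$.

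If $Y$ is a proper variety over an algebraically closed field, then $H^1(Y,\alpha_2)$ is the kernel of $\Fr$ on $H^1(Y,\cO)$. Since $E$ is supersingular, $H^1(E,\alpha_2)=H^1(E,\cO)$. We fix a generator $\xi$ of this line.

\begin{lemma}\label{lem:square}
We have $\xi\cup\xi=\delta(\gamma\xi)$ for some $\gamma\in k^\times$.
\end{lemma}

\begin{proof}
The map $\delta$ is bijective on $E$, so we have to show that $\xi\cup\xi\neq0$. Let $N$ be the Frobenius kernel of the group of Witt vectors of length two. This is the scheme $\alpha_2\times\alpha_2$ with the group law
\[
(a_0,a_1)+(b_0,b_1)=(a_0+b_0,\ a_1+b_1+a_0b_0).
\]
Represent $\xi$ by a \v Cech cocycle $(a_{ij})$. The coboundary of its lift $(a_{ij},0)$ is $(0,a_{ij}a_{jl})$. Hence $\xi\cup\xi$ is the obstruction to lifting $\xi$ along the first projection $N\to\alpha_2$.

For a finite commutative group scheme $G$ over $k$ with Cartier dual $G^D$, one has $H^1(E,G)=\Hom(G^D,\Pic_E)$ functorially in $G$ \cite[Prop.~III.4.16]{Milne}. The dual of $N\to\alpha_2$ is the inclusion $\alpha_2\subset\alpha_4$. A lift of $\xi$ would thus give a homomorphism $\alpha_4\to E$ which is nonzero on $\alpha_2$, and so is injective. The only connected subgroup scheme of order four of $E$ is $E[2]$, which is self-dual. But $\alpha_4$ is not self-dual, since its tangent space has dimension one and that of $N$ has dimension two.
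\end{proof}

Now let $S$ be a reduced affine $k$-scheme and let $A\to S$ be an abelian scheme with a presentation $P$. Since $H^2(C_i,\cO)=0$, the map $\delta$ induces an isomorphism
\[
H^1(C_i,\cO)/\Fr\,H^1(C_i,\cO)\xrightarrow{\ \sim\ }H^2(C_i,\alpha_2).
\]
A homomorphism $h\colon E_S\to A$ gives linear maps
\[
\varphi_{i,h}=\Lie(h^\vee\circ\nu_i)\colon H^1(C_i,\cO)\to H^1(E_S,\cO)=\cO(S)\cdot\xi .
\]

\begin{lemma}
The map $\varphi_{i,h}$ vanishes on the image of $\Fr$.
\end{lemma}

\begin{proof}
As $S$ is reduced, we may assume that it is the spectrum of an algebraically closed field. The homomorphism $h^\vee\nu_i$ kills the toric part of $\Pic^0_{C_i}$. It therefore factors through the product of the groups $\Pic^0_{C'}$, where $C'$ runs through the components of the normalisation of $C_i$. Each homomorphism $\Pic^0_{C'}\to E_S^\vee$ is dual to a homomorphism $E_S\to\Alb(C')$. So $\varphi_{i,h}$ is a sum of compositions
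\[
H^1(C_i,\cO)\to H^1(C',\cO)\xleftarrow{\ \sim\ }H^1(\Alb(C'),\cO)\to H^1(E_S,\cO),
\]
in which all arrows are pullbacks. They commute with $\Fr$, and $\Fr$ is zero on the last group.
\end{proof}

\begin{definition}
For homomorphisms $f,f'\colon A\to E_S$ and $h\colon E_S\to A$, we define $T_P(f,f',h)\in\cO(S)$ by
\[
T_P(f,f',h)\cdot\xi=\sum_i\varphi_{i,h}\,\delta^{-1}\bigl((fc_i)^*\xi\cup(f'c_i)^*\xi\bigr).
\]
\end{definition}

The definition commutes with base change between reduced affine $k$-schemes. By gluing we obtain a function $T_P(f,f',h)\in H^0(S,\cO)$ on any reduced $k$-scheme $S$, again compatible with base change.

\begin{lemma}\label{lem:properties}
Let $P$ be a presentation of degree $m$.
\begin{enumerate}
\item[(a)] $T_P$ is additive in each argument and symmetric in the first two.
\item[(b)] $T_P(f,f',h)$ vanishes at every geometric point $s$ at which $f_s^*\xi=0$ in $H^1(A_s,\cO)$.
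\item[(c)] For $c\in\Lambda$ we have $T_P(c\circ f,f',h)=c\,T_P(f,f',h)$ and $T_P(f,f',h\circ c)=c^2\,T_P(f,f',h)$.
\item[(d)] If $S=\Spec k$, then $T_P(f,f,h)\cdot\xi=m\gamma\,(fh)^*\xi$.
\end{enumerate}
\end{lemma}

\begin{proof}
All claims may be checked at geometric points. There $H^1(A,\alpha_2)\subset H^1(A,\cO)$, and $f^*\xi=\Lie(f^\vee)(\xi)$ is additive in $f$. This gives (a) and (b).

Replacing $f$ by $c\circ f$ multiplies $f^*\xi$ by $c^2$. By \eqref{eq:semilinear} it multiplies $T_P$ by $c^4=c$. Replacing $h$ by $h\circ c$ multiplies $\varphi_{i,h}$ by $c^2$. This gives (c).

Finally, Lemma~\ref{lem:square} shows that $(fc_i)^*\xi\cup(fc_i)^*\xi=\delta(\gamma\,c_i^*f^*\xi)$. Therefore
\[
T_P(f,f,h)\cdot\xi=\gamma\sum_i\Lie(h^\vee\circ\nu_i\circ c_i^*\circ f^\vee)(\xi)=m\gamma\,(fh)^*\xi.\qedhere
\]
\end{proof}

By (a), $T_P$ extends to homomorphisms with coefficients in $\bb Z_{(2)}$, and it only depends on its arguments modulo $2$.

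\subsection{Rigidity along complete curves}

\begin{proposition}\label{prop:rigid}
Let $D$ be a smooth projective connected curve over $k$ and $A\to D$ an abelian scheme. Let $f,f'\in\Hom(A,E_D)\otimes\bb Z_{(2)}$ and $h\in\Hom(E_D,A)\otimes\bb Z_{(2)}$. Suppose that $f_t^*\xi=0$ for some $t\in D(k)$. Then $T_P(f,f',h)=0$ for every presentation $P$ of the geometric generic fibre of $A$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:extend}(b), $P$ extends over a smooth projective connected curve $D'$ which is finite over $D$. The function $T_P(f,f',h)$ is regular on $D'$, hence constant. It vanishes above $t$ by Lemma~\ref{lem:properties}(b).
\end{proof}

\section{Cyclic cubics and abelian fivefolds of signature \texorpdfstring{$(4,1)$}{(4,1)}}\label{sec:cyclic}

Consider the functor on $W$-schemes which classifies the following data:
\begin{enumerate}
\item an abelian scheme $A$ of relative dimension five with an action of $\Lambda$, such that $\omega$ has characteristic polynomial $(Z-\omega)^4(Z-\bar\omega)$ on $\Lie A$;
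\item a principal polarisation whose Rosati involution induces conjugation on $\Lambda$;
\item an isomorphism $(\bb Z/5)^{10}\cong A[5]$.
\end{enumerate}
It is represented by a quasi-projective scheme, which is smooth of relative dimension four over $W$ because $2$ is unramified in $\Lambda$ \cite[Prop.~2.1]{KR}.

The equation $y^2+y=x^3$ defines a lift $\mathcal E$ of $E$ to $W$, together with the action of $\Lambda$. Let $\bar{\mathcal E}$ be the same curve with the conjugate action. We equip $\mathcal E^4\times\bar{\mathcal E}$ with the product polarisation and some level structure. Let $\cM$ be the connected component of the moduli scheme which contains this $W$-point. Its reduction is a point
\[
\mathbf x\in\cM(k),\qquad\text{with abelian variety}\quad A_0=E^4\times\bar E.
\]
The scheme $\cM$ is regular and connected, and its generic fibre $\cM_\eta$ has a rational point. So $\cM_\eta$ is geometrically irreducible. It follows that $\cM(\bb C)$ is a quotient of the ball $\bb B^4$ of negative lines attached to the standard unimodular hermitian lattice $\Lambda^{4,1}$.

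For a smooth cyclic cubic threefold $X$, the covering automorphism makes $H^3(X,\bb Z)$ into a $\Lambda$-module. We use the following theorem of Allcock, Carlson and Toledo.

\begin{theorem}[{\cite[\S2, in particular Thm.~2.20]{ACT}}]\label{thm:ACT}
The hermitian lattice $H^3(X,\bb Z)$ is isomorphic to $\Lambda^{4,1}$. The period map identifies the moduli space of smooth complex cubic surfaces with $(\bb B^4\setminus\mathcal H)/\Aut(\Lambda^{4,1})$, where $\mathcal H$ is the union of the hyperplanes orthogonal to the vectors of norm one.
\end{theorem}

\begin{corollary}\label{cor:open}
There is a nonempty open subscheme $U\subset\cM_\eta$ such that the principally polarised abelian variety at any point of $U(\bb C)$ is the intermediate Jacobian of a smooth cyclic cubic threefold.
\end{corollary}

\begin{proof}
Let $U$ be the open locus where the principally polarised abelian variety is indecomposable. It is nonempty, because intermediate Jacobians of smooth cubic threefolds are indecomposable \cite{CG}. A vector of norm one orthogonal to a point of $\bb B^4$ spans a unimodular sub-Hodge structure of rank two over $\bb Z$, and this splits off. So $U(\bb C)$ avoids the image of $\mathcal H$, and Theorem~\ref{thm:ACT} applies.
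\end{proof}

\section{Fermat curves in characteristic two}\label{sec:fermat}

\subsection{A complete family of abelian threefolds}

Consider the smooth curve
\[
D=\{t_1^3+t_2^3+t_3^3=0\}\subset\bb P^2_k
\]
with the points $t^0=(1:1:0)$ and $t^1=(0:1:1)$.

Let $z=x/y$ be the standard parameter at the origin of $E$, so that $\omega^*z=\omega z$. The formal group law is $z+z'+z^2z'^2$ up to terms of degree at least five \cite[IV.1]{Silverman}. It commutes with $\omega$, so the remaining terms have degree at least seven. Hence
\[
E[2]=\Spec k[z]/(z^4),\qquad z\oplus z'=z+z'+z^2z'^2 .
\]
The Frobenius kernel $E[\Fr]$ and the quotient $E[2]/E[\Fr]$ are copies of $\alpha_2$, with coordinates $z$ and $z^2$.

\begin{definition}
Let $H\subset E[2]^3\times D$ be the closed subscheme given by
\[
t_iz_j^2=t_jz_i^2\quad(1\le i<j\le3),\qquad t_1z_1+t_2z_2+t_3z_3=0.
\]
\end{definition}

\begin{lemma}\label{lem:H}
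$H$ is a finite flat subgroup scheme of order $8$ over $D$. It is stable under $\Lambda$ and isotropic for the product of the Weil pairings.
\end{lemma}

\begin{proof}
We work on an open set where one of the $t_i$ is normalised to $1$. The first set of equations says that $z_i^2=t_iu$ for a unique section $u$ of $\alpha_2$. It defines a subgroup scheme $G$, which is an extension of $\alpha_2$ by $E[\Fr]^3$ and hence is flat of order $16$. The function $\ell=\sum t_iz_i$ on $G$ satisfies
\[
\ell(z\oplus z')=\ell(z)+\ell(z')+uu'\textstyle\sum t_i^3=\ell(z)+\ell(z'),\qquad \ell^2=u\textstyle\sum t_i^3=0 .
\]
So $\ell$ is a homomorphism $G\to\alpha_2$. It is already surjective on $E[\Fr]^3$. Its kernel $H$ is therefore flat of order $8$. The equations show that $H$ is stable under $\omega$.

It suffices to check isotropy on the geometric generic fibre. Every bicharacter of $\alpha_2\times\alpha_2$ has the form $(a,b)\mapsto1+cab$ for a constant $c$. The Weil pairing of $E[2]$ is invariant under $\omega$. On $E[\Fr]\times E[\Fr]$ this gives $c=\omega^2c$, so the pairing is trivial there. On $E[\Fr]\times E[2]$ it is then of the form $1+czz'^2$.

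Let $z$ be a point of $H'=H\cap E[\Fr]^3$ and $z'$ a point of $H$. Since $u'^2=0$, they pair to
\[
\prod_i(1+cz_it_iu')=1+cu'\ell(z)=1.
\]
Thus the pairing on $H$ factors through $H/H'$, which $u$ identifies with $\alpha_2$. On this quotient $\omega$ acts by $\omega^2$. An invariant bicharacter $1+c'uu'$ satisfies $c'=\omega^4c'$ and is trivial.
\end{proof}

Let $q\colon E_D^3\to Y=E_D^3/H$ be the quotient, and let $\lambda$ be the product polarisation of $E^3$. The kernel of $2\lambda$ has order $64$, and $H$ is a maximal isotropic subgroup of it. So $2\lambda$ descends to a principal polarisation of $Y$, see \cite[\S23]{Mumford} and \cite{MB}. The action of $\Lambda$ descends as well, and the Rosati involution induces conjugation. Since $H$ is killed by $2$, there is a unique homomorphism
\[
f\colon Y\to E_D\qquad\text{with}\qquad f\circ q=2\,\pr_1 .
\]

\begin{lemma}\label{lem:fibres}
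\begin{enumerate}
\item[(a)] The fibre $Y_{t^0}$ is isomorphic to $E^2\times\bar E$, compatibly with $\Lambda$ and with the polarisations, in such a way that $f_{t^0}=\pr_1+\pr_2$.
\item[(b)] We have $f_{t^1}^*\xi=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
At $t^0$ the subgroup is $\{z_1=z_2,\ z_3^2=0\}$. This is the kernel of the $\Lambda$-linear isogeny
\[
E^3\to E^2\times\bar E,\qquad(Q_1,Q_2,Q_3)\mapsto(Q_1+Q_2,\ Q_1-Q_2,\ \Fr(Q_3)),
\]
which pulls the product polarisation back to $2\lambda$. The sum of the first two coordinates is $2Q_1$. This proves (a).

In the same way $Y_{t^1}\cong\bar E\times E^2$, with first coordinate $\Fr(Q_1)$. So $f_{t^1}$ is the first projection followed by the Verschiebung $\bar E\to E$. The pullback of the Verschiebung on $H^1(\cO)$ is the differential of its dual $\Fr$, which is zero.
\end{proof}

In particular $Y$ has signature $(2,1)$, since the signature is constant on the connected curve $D$.

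\subsection{A configuration of curves through one point}

A row vector $a\in\Lambda_{(2)}^4$ defines two homomorphisms with coefficients in $\bb Z_{(2)}$:
\begin{align*}
a&\colon A_0\to E,&(Q_1,\dots,Q_4,\bar Q)&\mapsto\textstyle\sum a_iQ_i,\\
a^\dagger&\colon E\to A_0,& Q&\mapsto(\bar a_1Q,\dots,\bar a_4Q,0).
\end{align*}

\begin{proposition}\label{prop:curves}
Let $g$ be a unitary $4\times4$ matrix over $\Lambda[1/3]$ with rows $r_1,\dots,r_4$. Then there is a $k$-morphism $d_g\colon D\to\cM_k$ with $d_g(t^0)=\mathbf x$ whose abelian scheme $\cA_g\to D$ carries elements
\[
f_g,p_3,p_4\in\Hom(\cA_g,E_D)\otimes\bb Z_{(2)},\qquad h_3,h_4\in\Hom(E_D,\cA_g)\otimes\bb Z_{(2)}
\]
with the following properties:
\begin{enumerate}
\item[(a)] at $t^0$ we have $f_g=r_1+r_2$, and $p_j=r_j$, $h_j=r_j^\dagger$ for $j=3,4$;
\item[(b)] at $t^1$ we have $f_g^*\xi=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
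Put $\cA_1=Y\times E^2$. By Lemma~\ref{lem:fibres} its fibre at $t^0$ is $A_0$, where we count the two constant factors as the third and fourth copies of $E$. If $g$ is the identity, we take $f$ together with the projections to and the inclusions of the constant factors.

The scheme $\cA_1$ is the quotient of a constant abelian scheme by a subgroup of order $8$. Hence its $3$-adic Tate module and its $5$-torsion are constant. For general $g$, the map $g\times\mathrm{id}$ is a $\Lambda$-linear quasi-isogeny of $A_0$. It preserves the polarisation and is an isomorphism away from $3$. The image of $T_3A_0$ under it is a self-dual $\Lambda$-stable lattice in $T_3A_0\otimes\bb Q$.

This lattice defines a principally polarised abelian scheme $\cA_g\to D$ with an action of $\Lambda$, and a quasi-isogeny $\psi\colon\cA_g\to\cA_1$ which is an isomorphism away from $3$. By construction, the fibre of $\psi$ at $t^0$ is identified with $g\times\mathrm{id}\colon A_0\to A_0$. The level structure of $\mathbf x$ extends over $D$. As $D$ is connected, we obtain a morphism $d_g$ to the component $\cM$.

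Finally we compose the five homomorphisms of $\cA_1$ with $\psi$ or $\psi^{-1}$. Property (a) holds because the columns of $g^{-1}$ are the conjugates of the rows of $g$. Property (b) follows from Lemma~\ref{lem:fibres}(b).
\end{proof}

\begin{definition}
Let $\cG$ be the finite set of unitary matrices obtained from
\[
\begin{pmatrix}1&0&0&0\\0&1&0&0\\0&0&1&0\\0&0&0&1\end{pmatrix}
\qquad\text{and}\qquad
\frac1{\sqrt{-3}}\begin{pmatrix}\sqrt{-3}&0&0&0\\0&1&1&1\\0&1&\omega&\omega^2\\0&1&\omega^2&\omega\end{pmatrix}
\]
by permuting the rows and multiplying them by powers of $\omega$. Here $\sqrt{-3}=1+2\omega\equiv1\pmod 2$.
\end{definition}

\begin{lemma}\label{lem:tensor}
Let $T\colon\bb F_4^4\times\bb F_4^4\times\bb F_4^4\to k$ be $\bb F_4$-trilinear and symmetric in the first two arguments, and let $\kappa\in k$. Suppose that
\begin{enumerate}
\item[(i)] $T(a,a,b)=\kappa\sum_ia_i^2b_i$ for all $a,b$;
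\item[(ii)] $T(r_1+r_2,r_j,r_l)=0$ for $j,l\in\{3,4\}$, whenever $r_1,\dots,r_4$ are the rows modulo $2$ of a matrix in $\cG$.
\end{enumerate}
Then $\kappa=0$.
\end{lemma}

\begin{proof}
Condition (ii) also holds with $\omega r_2$ in place of $r_2$. Hence $T(r_1,r_j,r_l)=0$ for $j,l\in\{3,4\}$. After permuting rows, we find for each matrix in $\cG$ that
\begin{equation}\label{eq:vanishing}
T(r_i,r_j,r_l)=0\qquad\text{whenever } i\notin\{j,l\}.
\end{equation}
We first apply this to the standard basis $e_1,\dots,e_4$. If $i\neq j$, then $i\notin\{j,l\}$ or $j\notin\{i,l\}$. By symmetry $T(e_i,e_j,e_l)=0$ in both cases. Together with (i) this gives
\[
T(a,a',b)=\kappa\sum_ia_ia_i'b_i .
\]
We now apply \eqref{eq:vanishing} to the last three rows of the second matrix:
\[
0=T\bigl((0,1,1,1),(0,1,\omega,\omega^2),(0,1,\omega^2,\omega)\bigr)=3\kappa=\kappa.\qedhere
\]
\end{proof}

\section{Lifting the curves to an arithmetic surface}\label{sec:lifting}

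\begin{definition}\label{def:contains}
Let $R$ be an excellent henselian local domain with a local homomorphism $W\to R$ which induces an isomorphism of residue fields. Let $\rho\colon\Spec R\to\cM$ be a $W$-morphism sending the closed point to $\mathbf x$. We say that $\rho$ \emph{contains the configuration} if for every $g\in\cG$ there are a prime $\mathfrak p_g\subset R$ containing $2$ and a dominant $k$-morphism $\varepsilon_g\colon\Spec R/\mathfrak p_g\to D$ such that
\begin{enumerate}
\item $\varepsilon_g$ sends the closed point to $t^0$;
\item $\Frac(R/\mathfrak p_g)$ is algebraic over $k(D)$;
\item the restriction of $\rho$ to $\Spec R/\mathfrak p_g$ is $d_g\circ\varepsilon_g$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:even}
Suppose that $\rho$ contains the configuration, and let $A\to\Spec R$ be the corresponding abelian scheme. Then every presentation of the geometric generic fibre of $A$ has even degree.
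\end{theorem}

\begin{proof}
Let $P$ be a presentation of degree $m$. By Lemma~\ref{lem:extend}(b) it extends over an integral scheme $S$ with a proper surjective morphism $\pi\colon S\to\Spec R$. The ring $H^0(S,\cO)$ is a domain which is finite over the henselian ring $R$, so it is local. By Stein factorisation, the closed fibre of $\pi$ is connected. Let $S_0$ be this fibre with its reduced structure. Then $H^0(S_0,\cO)=k$, and $A_{S_0}=A_0\times S_0$. We may therefore put
\[
T(a,a',b):=T_{P|_{S_0}}(a,a',b^\dagger)\in k\qquad(a,a',b\in\Lambda_{(2)}^4),
\]
and this value can be computed at any closed point of $S_0$.

By Lemma~\ref{lem:properties}(a) and (c), $T$ is an $\bb F_4$-trilinear map on $\bb F_4^4$ which is symmetric in the first two arguments. For linearity in $b$, note that $(cb)^\dagger=b^\dagger\circ\bar c$ and that $\bar c^{\,2}=c$ in $\bb F_4$. Part (d) of the lemma gives
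\[
T(a,a,b)=m\gamma\Bigl(\sum_ia_i\bar b_i\Bigr)^2=m\gamma\sum_ia_i^2b_i .
\]
So condition (i) of Lemma~\ref{lem:tensor} holds with $\kappa=m\gamma$.

We now check condition (ii). Fix $g\in\cG$ and $j,l\in\{3,4\}$. Choose a closed point of the fibre $\pi^{-1}(\mathfrak p_g)$, and let $V\subset S$ be its closure with the reduced structure. The function field of $V$ is algebraic over $k(D)$, and $A_V$ is the pullback of $\cA_g$. Thus $T_{P|_V}(f_g,p_j,h_l)$ is a regular function on $V$. By Propositions~\ref{prop:rigid} and~\ref{prop:curves}(b), it vanishes at the generic point of $V$, and hence everywhere. Since $\pi$ is proper, $V$ contains a closed point of $S_0$. This point lies over $t^0$. Evaluating there and using Proposition~\ref{prop:curves}(a), we obtain $T(r_1+r_2,r_j,r_l)=0$.

Lemma~\ref{lem:tensor} now shows that $m\gamma=0$ in $k$. As $\gamma\neq0$, the integer $m$ is even.
\end{proof}

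It remains to find a small ring $R$ of characteristic zero. The maps $\varepsilon_g$ are allowed to ramify, and this lets us fit any number of branches into a regular surface.

\begin{proposition}\label{prop:surface}
Let $Z\subset\cM_\eta$ be a proper closed subset. There is a morphism $\rho\colon\Spec R\to\cM$ containing the configuration such that $\Frac R$ has characteristic zero and transcendence degree one over $\bb Q$, and such that the generic point of $\Spec R$ maps to a non-closed point of $\cM_\eta\setminus Z$.
\end{proposition}

\begin{proof}
Let $n=|\cG|$. Choose elements $w_g\in W$ for $g\in\cG$ which are pairwise distinct modulo $2$, and put $\ell_g=v-w_gs\in W[s,v]$. Let $R$ be the henselisation of
\[
W[s,v]\Big/\Bigl(2-\prod_{g\in\cG}\ell_g\Bigr)
\]
at the maximal ideal $(2,s,v)$. This is an excellent regular local ring of dimension two with maximal ideal $\mathfrak m=(s,v)$. Its fraction field is algebraic over $\bb Q(s)$.

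Put $\mathfrak p_g=(\ell_g)$. Then $R/\mathfrak p_g$ is the henselisation $k[s]^h$ of $k[s]$ at the origin. The product $\prod_{g'\neq g}\ell_{g'}$ vanishes modulo $\mathfrak p_{g'}$ for $g'\neq g$. Modulo $\mathfrak p_g$ it is a nonzero constant times $s^{n-1}$. Hence
\begin{equation}\label{eq:conductor}
\text{the image of }\ \mathfrak m\to\prod_gR/\mathfrak p_g\ \text{ contains }\ \prod_gs^n\,k[s]^h .
\end{equation}

A local parameter $\tau$ at $t^0$ identifies $\cO^h_{D,t^0}$ with $k[\tau]^h$. We define $\varepsilon_g$ by $\tau\mapsto s^n$. The first two conditions of Definition~\ref{def:contains} are then satisfied.

Since $\cM$ is smooth over $W$, there is an \'etale map $(y_1,\dots,y_4)$ from a neighbourhood $\cM'$ of $\mathbf x$ to $\bb A^4_W$ which sends $\mathbf x$ to the origin of the special fibre. As $R$ is henselian, $W$-morphisms $\Spec R\to\cM$ sending the closed point to $\mathbf x$ correspond to tuples $(\rho_1,\dots,\rho_4)$ of elements of $\mathfrak m$. The same description holds for the rings $R/\mathfrak p_g$. We have $\varepsilon_g^*d_g^*y_i\in s^nk[s]^h$. By \eqref{eq:conductor} there are $\rho_i\in\mathfrak m$ with
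\[
\rho_i\equiv\varepsilon_g^*d_g^*y_i\pmod{\mathfrak p_g}\qquad\text{for all }g\in\cG.
\]
The resulting morphism $\rho$ contains the configuration. This remains true if we change the $\rho_i$ by multiples of $2$.

One of $\rho_1$ and $\rho_1+2s$ is transcendental over $\bb Q$, so we may assume that $\rho_1$ is. The image of $Z\cap\cM'$ in $\bb A^4$ lies in the zero set of a nonzero polynomial $G$ over $\Frac W$. Since $\Frac R$ has characteristic zero, there are integers $b_i$ with $G(\rho_1+2b_1,\dots,\rho_4+2b_4)\neq0$. The tuple $(\rho_i+2b_i)_i$ has all the required properties.
\end{proof}

\section{Applications}\label{sec:applications}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The principally polarised intermediate Jacobian of a smooth cubic threefold has an algebraic description as a Prym variety \cite[Appendix~C]{CG}. In particular it varies algebraically in families, and $J(X^\sigma)\cong(JX)^\sigma$ for every $\sigma\in\Aut(\bb C)$.

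Let $Z_0$ be the given closed subset of the moduli space of smooth cubic surfaces. Consider the set of points of $\cM(\bb C)$ whose principally polarised abelian variety is the intermediate Jacobian attached to a surface in $Z_0$. It is stable under $\Aut(\bb C/\Frac W)$. Its closure has dimension at most three, because the map from $\cM_\eta$ to the moduli space of principally polarised abelian fivefolds has finite fibres. So the closure comes from a proper closed subset $Z_1\subset\cM_\eta$.

We apply Proposition~\ref{prop:surface} to $Z=Z_1\cup(\cM_\eta\setminus U)$, with $U$ as in Corollary~\ref{cor:open}. Choose an embedding $\Frac R\subset\bb C$ over $W$, and let $L\subset\bb C$ be the algebraic closure of $\Frac R$. We obtain a point of $U(L)$ with abelian variety $A$. By Corollary~\ref{cor:open}, $A_{\bb C}\cong JX$ for a smooth cyclic cubic threefold $X$. Its branch surface does not lie in $Z_0$.

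Suppose that $m\,\theta^4/4!$ is algebraic on $JX$. By Lemmas~\ref{lem:minimal} and~\ref{lem:extend}(a), $A$ has a presentation of degree $m$ over $L$. Theorem~\ref{thm:even} shows that $m$ is even. By Voisin's criterion \cite[Thm.~1.7]{Voisin2017}, $X$ has no decomposition of the diagonal.

It remains to descend $X$. For $\sigma\in\Aut(\bb C/L)$ we have $J(X^\sigma)\cong JX$ as principally polarised abelian varieties. The Torelli theorem \cite{CG} gives $X^\sigma\cong X$. So the point of $X$ in the coarse moduli space of cubic threefolds is $L$-rational. As $L$ is algebraically closed, $X$ has a model over $L$. Its automorphism group is finite and linear, so the covering automorphism is defined over $L$ as well. Diagonalising it, we get an equation $x_4^3=F$ with coefficients in $L$. Let $K$ be the field which they generate.

Finally, $X$ has no model over $\overline{\bb Q}$. Otherwise $JX$, its endomorphisms and its torsion points would be defined over $\overline{\bb Q}$, and our point of $\cM_\eta$ would be closed. Hence $K$ has transcendence degree exactly one.
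\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:family}]
Let $X$ and $F$ be as above. Let $B$ be the spectrum of the $\overline{\bb Q}$-subalgebra of $\bb C$ generated by the coefficients of $F$ and the inverse of its discriminant. This is an integral curve, and $x_4^3=F$ defines a smooth family over it. The family is not isotrivial, since $X$ has no model over $\overline{\bb Q}$.

A point $b\in B(\bb C)\setminus B(\overline{\bb Q})$ is an embedding of $\overline{\bb Q}(B)$ into $\bb C$ over $\overline{\bb Q}$. Any two such embeddings differ by an automorphism $\sigma$ of $\bb C$. Thus $\mathcal X_b\cong X^\sigma$, and $\Tor(\mathcal X_b)=\Tor(X)=2$. In particular $\mathcal X_b$ is neither stably nor retract rational \cite{CTP}.

The Zariski closure of the images of all such curves is defined over $\overline{\bb Q}$. If it were a proper subset of the moduli space, then so would be the union of its finitely many Galois conjugates. This contradicts the last assertion of Theorem~\ref{thm:main}.
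\end{proof}

\begin{remark}
The argument cannot reach number fields. Definition~\ref{def:contains} requires curves in the special fibre of $\Spec R$, whereas a point of $\cM$ over a $2$-adic ring of integers reduces to a single closed point.
\end{remark}

\end{document}
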